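# Borel summability and resurgence of the $1/N$ expansion of Hankel determinants with a multi-cut potential

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the genus expansion of the Hermitian one-matrix model is Borel summable in all but finitely many directions, and that it is resurgent. This holds for every polynomial potential, any number of cuts and arbitrary complex filling fractions, provided the edges are of square-root type. We compute the jump of the Borel sum across a direction carrying a single saddle connection, confirming the dilogarithm and one-instanton formulas predicted in the physics literature. For a multi-cut regular potential, the Borel sum gives the Hankel determinant with an exponentially small relative error. As an application, we obtain large genus asymptotics of the free energies.

## 1. Introduction and main results

Let $V$ be a real polynomial of even degree with positive leading coefficient. This article concerns the Hankel determinant
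$$H_N(e^{-NV})=\det\Big(\int_{\mathbb R}x^{i+j}e^{-NV(x)}dx\Big)_{i,j=0}^{N-1},$$
which is, up to normalization, the partition function of the Hermitian matrix model.

The equilibrium measure $\mu_V$ minimizes $\iint\log|x-y|^{-1}d\mu\,d\mu+\int V d\mu$ among probability measures, and we write $I_V$ for the minimum. It is supported on intervals $[a_1,b_1],\dots,[a_k,b_k]$, with density $\pi^{-1}|h_V||\mathcal R|^{1/2}$. Here $\mathcal R(x)=\prod_j(x-a_j)(x-b_j)$ and $h_V$ is a polynomial. One calls $V$ *$k$-cut regular* if $h_V$ has no zero on the support and the Euler–Lagrange inequality is strict off it.

For such $V$, Charlier, Fahs, Webb and Wong [CFWW, Theorem 1.1] proved that
$$H_N(e^{-NV})=C_V(2\pi)^NN^{-k/12}e^{-N^2I_V}\big(\theta(N\Omega)+o(1)\big),\tag{1.1}$$
where $\theta$ is Riemann's theta function, $\Omega_j=\mu_V([a_{j+1},b_k])$, and
$$\begin{aligned}\log C_V={}&\tfrac k4\log2+k\zeta'(-1)-\log\theta(0)-\tfrac1{24}\sum_{\mathcal R(q)=0}\log\big(|h_V(q)||\mathcal R'(q)|^{1/2}\big)\\&+\tfrac18\Big(\sum_{l<j}\log\big((a_j-a_l)(b_j-b_l)\big)-\sum_{l,j}\log|b_j-a_l|\Big).\end{aligned}$$
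The case $k=1$, with $\theta\equiv1$, was known earlier; see [CFWW, Section 1.2].

The error in (1.1) has a complete expansion in $1/N$. This was proved in [EML] for one cut and in [BG] in general, following the predictions of [BDE, Ey]. The expansion is expected to diverge, which leads to three problems.

**(a) Summability.** Is the series Borel summable? This is commonly assumed in work on matrix models, topological strings and Painlevé equations.

**(b) Resurgence.** Can its Borel transform be continued endlessly, and what are its singularities? They are expected to lie at the actions of tunnelling eigenvalues [Da] and at periods of the spectral curve. Precise formulas were proposed in [MSW, GM, IM].

**(c) Accuracy beyond all orders.** Does the resummed series approximate $H_N$ with an exponentially small error?

We answer all three questions affirmatively.

### 1.1. Preliminary setup

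**Spectral curves.** Let $\mathcal R$ be any monic complex polynomial with $2k\ge2$ simple zeros, the *branch points*. Let $h$ be a polynomial that does not vanish at them. We call the zeros of $h$ *nodes*. Let $\Sigma$ be the compact Riemann surface of $\mathcal R^{1/2}$, with projection $x$, involution $p\mapsto\bar p$ and points at infinity $\infty_\pm$. Put
$$\lambda=y\,dx,\qquad y=h\,\mathcal R^{1/2}.$$
For a $k$-cut regular $V$ we take $y=\int\frac{d\mu_V(t)}{x-t}-\frac12V'(x)$ on the first sheet. Other choices correspond to complex potentials and filling fractions.

Fix a canonical homology basis $A_j,B_j$, $1\le j\le k-1$, with Abel map $u$ and period matrix $\tau$. Let $E$ be the prime form, and put
$$\mathsf e(p,q)=\frac1{E(p,q)\sqrt{dx(p)dx(q)}},\qquad\text{so that }\ \mathsf e(p,q)\sim\frac1{x(p)-x(q)}\ \text{ as }p\to q.$$
For $\xi=(\mu,v)\in\mathbb C^{k-1}\times\mathbb C^{k-1}$, set
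$$\theta(\mu,v)=\sum_{\nu\in\mathbb Z^{k-1}+\mu}e^{\pi i\nu\cdot\tau\nu+2\pi i\nu\cdot v}.$$
The function in (1.1) is $\theta(0,\cdot)$ in the basis of [CFWW], where $A_j$ surrounds the $j$th gap.

**The formal expansion.** We recall the topological recursion [EO] in its loop equation form [BEO]. Put $\omega_{0,1}=\lambda$ and $\omega_{0,2}=d_pd_q\log E(p,q)$. For $2g-2+n>0$ and $n\ge1$, there are unique symmetric meromorphic differentials $\omega_{g,n}$ on $\Sigma^n$ with the following properties. They have poles only at the branch points, their $A$-periods vanish, and
$$\begin{gathered}\omega_{g,n+1}(p,J)+\omega_{g,n+1}(\bar p,J),\\ \frac1{dx(p)^2}\Big[\omega_{g-1,n+2}(p,\bar p,J)+\sum_{\substack{g_1+g_2=g\\J_1\sqcup J_2=J}}\omega_{g_1,|J_1|+1}(p,J_1)\,\omega_{g_2,|J_2|+1}(\bar p,J_2)\Big]\end{gathered}\tag{1.2}$$
are regular in $p$ at the branch points.

Near a branch point $e$, let $\Phi=\int_e^p\lambda$. For $2g-2+n>0$,
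$$\sum_e\operatorname{Res}_e\Phi\,\omega_{g,n+1}(\cdot,J)=(2-2g-n)\,\omega_{g,n}(J).\tag{1.3}$$
For $n=0$, this defines the free energies $F_g=\omega_{g,0}$, $g\ge2$. The left side of (1.3) equals $0$ for $(g,n)=(0,2)$ and $-k/12$ for $(g,n)=(1,0)$. With these signs, the Gaussian curve has $F_g=B_{2g}/(2g(2g-2))$, where $B_{2g}$ is a Bernoulli number.

For a linear combination $\mathcal C$ of paths avoiding the branch points, define
$$\mathcal Z(\mathcal C)=\exp\sum_{2g-2+n>0}\frac{N^{2-2g-n}}{n!}\int_{\mathcal C}\cdots\int_{\mathcal C}\omega_{g,n}.$$
We study the formal series
$$\widehat F(N)=\sum_{g\ge2}F_gN^{2-2g},\qquad\widehat T(N;\xi)=\sum_{\nu\in\mathbb Z^{k-1}+\mu}e^{\pi i\nu\cdot\tau\nu+2\pi i\nu\cdot v}\,\mathcal Z(\nu\cdot B).\tag{1.4}$$
The first is the genus expansion. The second is the series of [Ey, EM], whose leading term is $\theta(\xi)$. **We always assume $\theta(\xi)\ne0$.**

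**Saddle connections.** A *trajectory* of direction $\alpha\in\mathbb R$ is a curve in $\mathbb C$ along which $e^{-i\alpha}\lambda$ is real. A *saddle connection* $\mathsf c$ is a trajectory joining two zeros of $y^2$. Its *action* is $S_{\mathsf c}=2\int_{\mathsf c}\lambda$, defined up to sign.

We use the following facts about polynomial quadratic differentials [St]:

- A zero of order $r$ emits $r+2$ trajectories of each direction, and each ends at another zero or at infinity.
- Two points are joined by at most one geodesic of the metric $|\lambda|$.
- The saddle connections of a given direction form a forest.

In particular, there are finitely many saddle connections. The directions $\arg(\pm S_{\mathsf c})$ are called *Stokes directions*, and the others *regular*. A *chamber* is a maximal interval of regular directions.

**Borel sums.** The Borel transform of $\widehat f=\sum_{n\ge0}f_nN^{-n}$ is $\mathcal B\widehat f(\zeta)=\sum_{n\ge1}f_n\zeta^{n-1}/(n-1)!$. Suppose it converges near $0$ and extends, with at most exponential growth, to a sector around $\arg\zeta=\alpha$. Then $\widehat f$ is *Borel summable* in the direction $\alpha$, with sum
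$$f_\alpha(N)=f_0+\int_0^{e^{i\alpha}\infty}e^{-N\zeta}\,\mathcal B\widehat f(\zeta)\,d\zeta.$$

### 1.2. Main results: summability and resurgence

**Theorem 1.1.** *For every spectral curve as above, $\widehat F$ and $\widehat T(\cdot\,;\xi)$ are Borel summable in every regular direction. Their Borel transforms extend holomorphically to the complement of the half-lines $\pm S_{\mathsf c}[1,\infty)$, where $\mathsf c$ runs over the saddle connections with at least one end at a branch point.*

For $L>0$, consider the finite set
$$\Lambda_L=\Big\{\sum_{\mathsf c}n_{\mathsf c}S_{\mathsf c}:\ n_{\mathsf c}\in\mathbb Z,\ \sum_{\mathsf c}|n_{\mathsf c}||S_{\mathsf c}|\le L\Big\}.$$

**Theorem 1.2.** *The functions $\mathcal B\widehat F$ and $\mathcal B\widehat T(\cdot\,;\xi)$ continue analytically along every path of length less than $L$ that starts at $0$ and afterwards avoids $\Lambda_L$.*

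Thus both series are resurgent, in the sense of endless continuability [CNP]. No genericity is assumed: $h$ may have multiple zeros, and several saddle connections may share a direction.

### 1.3. Main results: Stokes jumps

Let $\alpha_0$ be a Stokes direction. We write $F_\pm$ and $T_\pm$ for the Borel sums in the chambers just above and just below $\alpha_0$. We take $N$ large in a closed subsector of $|\arg N+\alpha_0|<\pi/2$, and choose signs so that $\arg S_{\mathsf c}=\alpha_0$. Two kinds of saddle connection need notation.

*Two branch points.* Suppose $\mathsf c$ joins two branch points. Let $\gamma$ be a lift to $\Sigma$ of a simple loop running closely around $\mathsf c$, oriented so that $\oint_\gamma\lambda=-S_{\mathsf c}$. Write its homology class as $\mathbf a\cdot A+\mathbf b\cdot B$. Continuation along $\gamma$ multiplies $p\mapsto\theta(\mu,v+u(p)-u(q))\,\mathsf e(p,q)$ by $\sigma_{\mathsf c}e^{2\pi i(\mathbf a\cdot\mu-\mathbf b\cdot v)}$. This defines a sign $\sigma_{\mathsf c}$.

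*A branch point and a node.* Suppose $\mathsf c$ runs from a branch point $e$ to a simple zero $z$ of $h$. For $x$ near $\mathsf c$, let $p$ be the lift for which $\varphi(x)=-2\int_e^p\lambda$ satisfies $\varphi(z)=S_{\mathsf c}$. Join $p$ to $\bar p$ by going back along $\mathsf c$, once counterclockwise around $e$, and out again. Define $\mathsf e(p,\bar p)$ by continuing the second variable along this path, and let $\mathcal C_x$ be the reversed path. Let $\Gamma$ be the union of the two trajectories from $z$ transversal to $\mathsf c$, oriented from the left of $\mathsf c$ to its right.

**Theorem 1.3.** *Suppose that $\mathsf c$ is the only saddle connection of direction $\alpha_0$.*

*(a) Let $\mathsf c$ join two branch points. Put $X=\sigma_{\mathsf c}e^{-NS_{\mathsf c}+2\pi i(\mathbf a\cdot\mu-\mathbf b\cdot v)}$ and $\mathsf L=\log(1-X)$. Then*
$$\frac{T_+\big(N;\,\mu+\frac{\mathbf b\,\mathsf L}{2\pi i},\,v+\frac{\mathbf a\,\mathsf L}{2\pi i}\big)}{T_-(N;\mu,v)}=\exp\Big(\frac{NS_{\mathsf c}\mathsf L-\operatorname{Li}_2(X)}{2\pi i}+(\mathbf b\cdot v)\,\mathsf L+\frac{(\mathbf a\cdot\mathbf b)\,\mathsf L^2}{4\pi i}\Big).\tag{1.5}$$

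*(b) Let $\mathsf c$ join a branch point to a simple zero of $h$. Then, to all orders of the saddle point expansion at that zero,*
$$e^{F_+-F_-}-1\sim\frac1{2\pi i}\int_\Gamma e^{-N\varphi(x)}\,\mathsf e(p,\bar p)\,\frac{\mathcal Z(\mathcal C_x)}{\mathcal Z(0)}\,dx.\tag{1.6}$$

Identity (1.5) is the Stokes automorphism conjectured by Iwaki and Mariño [IM], written for our curves and normalization. Formula (1.6) is the one-instanton amplitude of Mariño, Schiappa and Weiss [MSW].

### 1.4. Main results: asymptotics of $H_N(e^{-NV})$

**Theorem 1.4.** *Let $V$ be a $k$-cut regular polynomial. Use the homology basis of [CFWW], and let $\alpha\in(-\pi/2,\pi/2)$ be regular. Then there is $c>0$ such that, as $N\to\infty$,*
$$H_N(e^{-NV})=C_V(2\pi)^NN^{-k/12}e^{-N^2I_V}\,T_\alpha(N;0,N\Omega)\,\big(1+\mathcal O(e^{-cN})\big).\tag{1.7}$$

The same accuracy is reached by truncating $\widehat T$ after $\lfloor c'N\rfloor$ terms, with $c'>0$ small. One cannot expect equality in (1.7) in general, since $T_\alpha$ depends on $\alpha$.

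### 1.5. Application: large genus asymptotics

**Corollary 1.5.** *Let $\mathsf c$ be as in Theorem 1.3. Suppose that $|S_{\mathsf c}|<|S_{\mathsf c'}|$ for every other saddle connection $\mathsf c'$ with an end at a branch point. As $g\to\infty$, in case (a),*
$$F_g=\frac{\sigma_{\mathsf c}\,e^{\pi i\,\mathbf b\cdot\tau\mathbf b}}{2\pi^2}\,\frac{\Gamma(2g-1)}{S_{\mathsf c}^{2g-2}}\,\big(1+\mathcal O(g^{-1})\big).$$
*In case (b), with $p$ above $z$ and the square root pointing along $\Gamma$,*
$$F_g=-\frac{\mathsf e(p,\bar p)}{2\pi^2}\Big(\frac{2\pi S_{\mathsf c}}{\varphi''(z)}\Big)^{1/2}\frac{\Gamma(2g-\frac52)}{S_{\mathsf c}^{2g-2}}\,\big(1+\mathcal O(g^{-1})\big).$$

For one cut, the $F_g$ are, up to the Gaussian term, generating functions of maps of genus $g$. The second formula is then the prediction of [MSW].

### 1.6. Resummation of the $1/N$ expansion: a literature overview

The closest general theorem known to us is the factorial upper bound on $F_g$ of Borot, Eynard and Giacchetto [BEG]. It gives convergence of the Borel transform near the origin. Resurgence has been established in special situations, including explicit free energies [PS], the correlators of the Airy curve [EGGGL], and WKB solutions of Schrödinger equations [Ni].

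The series $\widehat T$ is known to be a formal isomonodromic tau function [Iw, MO]. Its Borel summability is assumed in the monodromy computations of [Iw, IM]. The evidence for the instanton formulas in [MSW, GM] is formal and numerical. We know of no earlier proof of summability or resurgence for general polynomial potentials.

Several ideas below are borrowed:

- The Riemann–Hilbert (RH) problem is a form of the nonabelianization of [GMN]. Related constructions appear in [BM, HN].
- The parametrices are those of [DKMVZ, Ko, CFWW].
- The differential identity uses the Malgrange form as studied in [Be]. Its relation to dilogarithms appears in [BK, CLT].
- Loop equations were derived from determinantal formulas in [BE].
- The principle that analytic transition maps should imply resurgence was proposed in [KS].

We do not treat $\beta$-ensembles with $\beta\ne2$, critical edges, or curves ramified at infinity.

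### 1.7. Outline of the remainder of the article

Section 2 solves an RH problem attached to each regular direction, for $N$ in a half-plane. Section 3 constructs its tau function and identifies the expansion with $\widehat T$, which gives summability. Section 4 shows that crossing a Stokes direction amounts to an exact change of the jump data, and proves Theorem 1.3. Section 5 converts these changes into analytic continuation in the Borel plane. Section 6 proves Theorem 1.4.

## 2. Analysis of the Riemann–Hilbert problem $M$

Fix a regular direction $\alpha$. Estimates are for $N\to\infty$ in closed subsectors of $|\arg N+\alpha|<\pi/2$, and are locally uniform in $\xi$. *Exponentially small* means $\mathcal O(e^{-c|N|})$, and *tempered* means $\mathcal O(|N|^C)$.

Consider bounded holomorphic functions on finitely many open sectors covering a neighbourhood of $N=\infty$. We call them a *Gevrey family* if they differ by exponentially small amounts on overlaps. We use two classical theorems [LR], both uniform in parameters.

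- **Ramis–Sibuya.** The members of a Gevrey family share an asymptotic expansion. On closed subsectors, the $n$th remainder is $\mathcal O(C^nn!\,|N|^{-n})$. In particular, they are exponentially small if the expansion vanishes.
- **Watson.** A holomorphic function with such an expansion, on a sector of opening greater than $\pi$ bisected by $-\alpha$, is the Borel sum of the expansion in the direction $\alpha$.

### 2.1. The RH problem

The trajectories of direction $\alpha$ issuing from the branch points and nodes are called *rays*. We orient them towards infinity, with the $+$ side on the left. They cut $\mathbb C$ into simply connected *faces*.

The unknown is a $\mathbb C^2$-valued function $\psi$ on the preimage of the faces in $\Sigma$. We write $M(x)=(\psi(p),\psi(\bar p))$, and denote the rows of $M^{-1}$ by $\psi^*(p)$ and $\psi^*(\bar p)$.

Along a ray $\ell$ from a zero $z$, we order the columns so that $p$ is the *recessive* lift. This means that
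$$\varphi_\ell(x)=-2\int_z^p\lambda\in e^{i\alpha}\mathbb R_+.$$

**The RH problem for $M$**

(a) $M$ is holomorphic in each face and continuous up to its boundary.

(b) On each ray, $M_+=M_-G_\ell$, where
$$G_\ell(x)=\begin{pmatrix}\kappa_\ell&s_\ell\,e^{-N\varphi_\ell(x)}\\0&\kappa'_\ell\end{pmatrix}.\tag{2.1}$$

(c) As $x\to\infty$ between two consecutive rays, $M$ has an invertible limit and $M'=\mathcal O(x^{-2})$.

The data $G=(\kappa_\ell,\kappa'_\ell,s_\ell)_\ell$ are constants with $\kappa_\ell\kappa'_\ell\neq0$. We impose two conditions on them.

(i) The product of the matrices $G_\ell(z)$ around each zero $z$, including the reorderings of columns, is $I$.

(ii) The diagonal entries attached to the lifted rays ending at $\infty_+$ have product $1$, and likewise for $\infty_-$.

These conditions define a complex manifold $\mathcal X_\alpha$. Indeed, (i) is cut out submersively, because two consecutive rays carry opposite triangular subalgebras. Given (i), the two conditions in (ii) are locally equivalent, as one sees by taking determinants.

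To check the remaining condition, consider the six lifted rays from a branch point. Some consecutive pair ends at different points $\infty_\pm$. Rescaling $\psi$ in the corner between them preserves (i) and rescales the product in (ii). So this condition is also submersive.

Let $\sigma_3=\operatorname{diag}(1,-1)$. By (i), the restriction of $Me^{N\sigma_3\int^p\lambda}$ to any face extends to an entire function. The extensions from different faces differ by constant right factors. Consequently,
$$\mathcal A(x)=M'M^{-1}+Ny(p)\,M\sigma_3M^{-1}\quad\text{is entire}.\tag{2.2}$$
By Liouville's theorem, $\det M$ is constant on each face, and $M$ is unique up to a constant left factor.

As $\alpha$ moves in a chamber, the rays move by an isotopy. Each sweeps a given point at most once, and (2.1) stays bounded in the swept region. So the solutions for different $\alpha$ in a chamber are facewise analytic continuations of each other.

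### 2.2. Main parametrix

Put
$$K_\infty(p,q)=\frac{\theta(\mu,v+u(p)-u(q))}{\theta(\mu,v)}\,\mathsf e(p,q).$$
Let $m(p)\in\mathbb C^2$ have as its components the limits of $(x(p)-x(q))K_\infty(p,q)$ as $q\to\infty_\pm$.

The vector $m$ is multivalued, with scalar multipliers. These are $\pm e^{2\pi i\mu_j}$ along $A_j$, $\pm e^{-2\pi iv_j}$ along $B_j$, and $-1$ around each branch point on $\Sigma$. It is regular at $\infty_\pm$ and is $\mathcal O(|x-e|^{-1/4})$ at a branch point $e$.

Let $M_\infty=(m(p),m(\bar p))$, and let $m^*$ denote the rows of its inverse. Then $\det M_\infty$ is locally constant, and
$$K_\infty(p,q)=\frac{m^*(q)m(p)}{x(p)-x(q)},\qquad m^*dm=\sum_j\partial_{v_j}\log\theta(\xi)\,du_j.\tag{2.3}$$
To see this, form the $2\times2$ matrix of values of $(x-x')K_\infty$ above $x$ and $x'$. As a function of $x$, it has the same monodromy and bounds as $M_\infty$, and it equals $I$ at $x=x'$. Liouville's theorem gives the first identity. Expanding it on the diagonal gives the second.

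We now define data $G(\xi)\in\mathcal X_\alpha$. On each lifted face, choose a nonzero constant multiple of a branch of $m$. Define the diagonal entries by $M_{\infty,+}=M_{\infty,-}\operatorname{diag}(\kappa_\ell,\kappa'_\ell)$. On rays from nodes, put $s_\ell=0$.

On the rays from a branch point $e$, condition (i) determines $s_\ell$. Let $m^\circ$ be the continuation of $m$ once counterclockwise around $e$ in the plane, so that $m^{\circ\circ}=-m$. In the frame $(m,m^\circ)$, condition (i) reads
$$\begin{pmatrix}1&0\\-s_1&1\end{pmatrix}\begin{pmatrix}1&s_2\\0&1\end{pmatrix}\begin{pmatrix}1&0\\-s_3&1\end{pmatrix}=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.$$
Its only solution is $s_1=s_2=s_3=-1$. Thus
$$s_\ell=-1\quad\text{if }M_\infty=(m,m^\circ)\text{ on both sides of }\ell.\tag{2.4}$$

### 2.3. Local parametrices and the small norm problem

Fix small discs $U_e$ around the branch points.

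**Lemma 2.1.** *For $G=G(\xi)$ and large $N$, the RH problem has a solution, and $M^{\pm1}$ and $(1+|x|^2)M'$ are uniformly tempered. Outside the discs, $M=RM_\infty$. As $\alpha$ varies, $R$ forms a Gevrey family, uniformly in $x$. So do $(1+|x|^2)R'$ and the coefficients of the expansion of $R$ at $x=\infty$. The common expansion is*
$$\widehat R=I+\sum_{j\ge1}R_j(x)N^{-j},$$
*where each $R_j$ is rational, vanishes at infinity, and has poles only at the branch points. These statements hold holomorphically and locally uniformly in $\xi$ and in the curve.*

*Proof.* We use the Airy parametrix, as in [CFWW, Section 6.1]. Let $\ell$ be one of the rays from $e$. Put $z=(3N\varphi_\ell/4)^{2/3}$ and $m_0=(z^{-1/4},z^{1/4})^T$.

In each corner at $e$, take the two solutions $(f,-f')^T$ of $f''=zf$ that decay on the bounding rays. Normalize them to be asymptotic to branches of $m_0e^{-2z^{3/2}/3}$, and divide by those exponentials. Multiply on the left by $(m,m^\circ)(m_0,m_0^\circ)^{-1}$. This factor is single-valued and $\mathcal O(|x-e|^{-1/2})$, hence holomorphic and invertible in $U_e$.

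After scaling its columns to match the chosen branches, the resulting matrix $P$ has the jumps (2.1). Each decaying solution is used only within an angle $\pi-\delta$ of its central direction, for some $\delta>0$. Therefore
$$PM_\infty^{-1}\sim I+\sum_{j\ge1}\Delta_j(x)N^{-j}$$
uniformly on $\partial U_e$. The $\Delta_j$ are independent of $\alpha$, and are meromorphic in $U_e$ with their only pole at $e$.

Put $R=MP^{-1}$ in the discs and $R=MM_\infty^{-1}$ outside. The jumps of $R$ are $I+\mathcal O(1/N)$ on the circles. On the remaining parts of the rays, they differ from $I$ by exponentially small terms that decay faster than any power of $x$. The small norm theorem gives the solution and its expansion. Since the jumps are analytic, the bounds hold up to the contours.

Now compare two directions allowed for the same $N$. On the circles, their parametrices differ only between corresponding rays. There they differ by triangular factors exponentially close to $I$. Hence the two solutions $R$ differ by an exponentially small amount.

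For nearby curves, the contours outside the discs can be kept fixed, and the jumps depend holomorphically on all parameters. $\square$

Crossing a Stokes direction will produce nonzero entries $s_\ell$ at the nodes, so we also need nearby data. Use local coordinates on $\mathcal X_\alpha$ to write $G=G(\xi)+\eta$.

**Lemma 2.2.** *There is $C$ such that, for $|\eta|\le|N|^{-C}$, the RH problem has a solution holomorphic in $(N,\eta)$. It satisfies the tempered bounds of Lemma 2.1.*

*Proof.* Let $M^0$ be the solution for $\eta=0$. We look for $M=\widetilde RM^0Y$, with $Y$ defined as follows.

In the disc of radius $1/|N|$ around a zero $z$, let $Y$ be a constant matrix in each corner, conjugated by $e^{N\sigma_3\int_z\lambda}$. By (i), the constants can be chosen so that $M^0Y$ has the jumps $G$ there.

Outside a large fixed circle, let $Y$ be constant and diagonal between consecutive rays. By (ii), it can be chosen to correct the diagonal entries of the jumps. Put $Y=I$ elsewhere.

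We have $Y=I+\mathcal O(|\eta|)$. So the jumps of $\widetilde R$ differ from $I$ by $\mathcal O(|N|^{C'}|\eta|)$, with rapid decay at infinity. The Cauchy operators on these contours are uniformly bounded in $L^2$, and the small norm theorem applies for large $C$. Analyticity of the jumps gives pointwise bounds, with a loss of a power of $|N|$. $\square$

## 3. Differential identities and the tau function

### 3.1. The Malgrange form

Let $d$ be the differential in the variables $(N,G)$, and define
$$\Theta=\frac1{2\pi i}\sum_\ell\int_\ell\operatorname{tr}\big(M_-^{-1}M_-'\;dG_\ell\,G_\ell^{-1}\big)\,dx.\tag{3.1}$$
Its coefficients are tempered. By Cauchy's theorem, it does not depend on $\alpha$ within a chamber. For the same reason, it is unchanged if the columns of $M$ on a face are rescaled by parameter-dependent constants.

**Lemma 3.1.** *The form $d\Theta$ is the pull-back of a holomorphic $2$-form on $\mathcal X_\alpha$. In particular, it involves neither $N$ nor $dN$.*

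*Proof.* Let $\delta_1,\delta_2$ be coordinate derivatives. Put $b_i=\delta_iM\,M^{-1}$ and $c_i=\delta_iG\,G^{-1}$. The jump of $b_i$ across a ray is $\Delta_i=M_-c_iM_-^{-1}$.

We have $\delta_i(M^{-1}M')=M^{-1}b_i'M$ and $\delta_1c_2-\delta_2c_1=[c_1,c_2]$. So the integrand of $2\pi i\,d\Theta(\delta_1,\delta_2)$ is
$$\operatorname{tr}\big(b_1'\Delta_2-b_2'\Delta_1+M'M^{-1}[\Delta_1,\Delta_2]\big),$$
evaluated on the minus side.

The jump of $\operatorname{tr}(b_1'b_2)$ is $\operatorname{tr}(b_1'\Delta_2+\Delta_1'b_2+\Delta_1'\Delta_2)$. By Cauchy's theorem, its total integral over the rays vanishes. Subtract it, and use $\Delta_1'=[M'M^{-1},\Delta_1]+Mc_1'M^{-1}$. What remains is
$$-\frac{d}{dx}\operatorname{tr}(b_2\Delta_1)-\operatorname{tr}(c_1'c_2).$$
The last trace vanishes, because $c_1'$ is strictly upper triangular.

Only boundary terms are left. Number the rays cyclically around a zero, or around infinity. There $\sum_j\Delta_{1,j}=0$, while the value of $b_2$ on the $j$th ray is a common matrix plus $\sum_{i<j}\Delta_{2,i}$. So the boundary term is $\pm\sum_{i<j}\operatorname{tr}(\Delta_{2,i}\Delta_{1,j})$. This depends only on the values of the $G_\ell$ at that point and on their variations, and these do not involve $N$. $\square$

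For the next two subsections, take $G=G(\xi)$. Define
$$K(p,q)=\frac{\psi^*(q)\psi(p)}{x(p)-x(q)},\qquad K(p,p)=\psi^*(p)\psi'(p),\qquad w=K(p,p)\,dx.$$
By continuity, $K(p,\bar p)=\psi^*(\bar p)\psi'(p)$. Hats denote the formal series obtained by replacing $\psi$ with $\widehat Rm$.

To the derivatives $\delta=\partial_N,\partial_{v_j},\partial_{\mu_j}$, associate respectively the functionals
$$\mathcal I_\delta=\sum_e\operatorname{Res}_e\Phi\,(\cdot),\qquad\oint_{A_j},\qquad\oint_{B_j}.$$

**Lemma 3.2.** *The functions $\Theta(\delta)$ form Gevrey families. For $p,q$ above the faces and outside the discs,*
$$\Theta(\delta)\sim\mathcal I_\delta\widehat w,\qquad\delta\widehat K(p,q)=-\mathcal I_\delta\big[\widehat K(p,\cdot)\widehat K(\cdot,q)\,dx\big].\tag{3.2}$$
*Here the cycles are represented by the chains constructed in the proof.*

*Proof.* The function $\delta M\,M^{-1}$ is a constant plus the Cauchy integral of its jump. Hence
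$$\delta K(p,q)=\frac1{2\pi i}\sum_\ell\int_\ell\frac{\psi^*(q)\,M_-\,\delta G\,G^{-1}M_-^{-1}\,\psi(p)}{(x-x(p))(x-x(q))}\,dx.\tag{3.3}$$
Outside the discs, $\delta G\,G^{-1}$ equals $\operatorname{diag}(\delta\log\kappa,\delta\log\kappa')$ up to exponentially small terms.

Inside $U_e$, it equals $f_--Gf_+G^{-1}$ for a diagonal matrix $f=\operatorname{diag}(f(p),f(\bar p))$. For $\delta=\partial_N$, one takes $f=\Phi$. Otherwise $f$ is constant in each corner, since by (2.4) the jumps vary only through rescalings of columns.

By Cauchy's theorem, the integrals over the rays in $U_e$ become integrals over $\partial U_e$. In (3.3), the matrix in the numerator becomes $MfM^{-1}$. In (3.1), the trace becomes $\operatorname{tr}(M^{-1}M'f)$. Together with Lemma 2.1, this proves the Gevrey property, and also (3.2) for $\partial_N$.

For the other derivatives, we have obtained integrals over a chain $\mathcal C$ on $\Sigma$. It consists of lifted rays with weights $\delta\log\kappa$ or $\delta\log\kappa'$, and arcs with weights $f$. This chain is closed. The multiplier of $m$ along any loop $\gamma'$ satisfies
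$$\delta\log(\text{multiplier along }\gamma')=-\,\mathcal C\cdot\gamma',\tag{3.4}$$
where the dot is the intersection number. So $\mathcal C$ is homologous to $2\pi iA_j$ for $\partial_{v_j}$, and to $2\pi iB_j$ for $\partial_{\mu_j}$. $\square$

### 3.2. Loop equations

Let
$$W_n(p_1,\dots,p_n)=\det\big[\widehat K(p_i,p_j)\big]_{i,j=1}^n\prod_idx(p_i),\qquad W_0=1.$$
We also use a *marked* version. For two nearby points $p_0,q_0$ in one lifted face, border the determinant by the row $\widehat K(p_0,\cdot)$ and the column $\widehat K(\cdot,q_0)$. Then $W_0=\widehat K(p_0,q_0)$.

**Lemma 3.3.** *In both versions, the coefficients of $W_n$ are symmetric meromorphic differentials with the following properties.*

*(L1) The poles of $p\mapsto W_{n+1}(p,J)$ lie at the branch points, the points of $J$ and the marked points. At $p_i\in J$, the principal part is that of $\omega_{0,2}(p,p_i)W_{n-1}(J\setminus p_i)$. At $p_0$ and $q_0$ the poles are simple, with residues $W_n(J)$ and $-W_n(J)$.*

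*(L2) $W_{n+1}(p,J)+W_{n+1}(\bar p,J)$ is regular at the branch points.*

*(L3) The following is regular at the branch points:*
$$dx(p)^{-2}\big[W_{n+2}(p,\bar p,J)+N\lambda(p)W_{n+1}(\bar p,J)+N\lambda(\bar p)W_{n+1}(p,J)\big].$$

*Proof.* The multipliers of $m$ and $m^*$ cancel in the determinant. Property (L1) follows from the simple pole of $\widehat K$ on the diagonal. By symmetry in $p$ and $p_i$, there is no residue at $p_i$.

For (L2), expand the determinant over permutations and sum over the two lifts of $x$. A fixed point contributes $\operatorname{tr}M^{-1}M'=0$. In every other term, $p$ enters only through $x$ and $\psi(p)\psi^*(p)$. The latter sums to $I$.

For (L3), consider the exact determinant that gives $W_{n+2}(p,\bar p,J)$. Add $Ny(p)$ and $Ny(\bar p)$ to the two corresponding diagonal entries. Their $2\times2$ block becomes the transpose of $M^{-1}\mathcal AM$.

Conjugating this block by $M$ leaves a determinant in which $x$ appears only through $\mathcal A(x)$ and the Cauchy denominators. By (2.2), it is holomorphic in $U_e$. Its expansion is uniform on $\partial U_e$, so every coefficient is holomorphic in $U_e$. The additional term $-N^2y^2W_n$ is also holomorphic there. $\square$

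We record a consequence. Let $D_n=\sum_jD_n^{(j)}N^{-j}$ be any system satisfying (L1)–(L3), and suppose all its coefficients with $j<r$ vanish. By (L2) and (L3), each $D_n^{(r)}$ is regular at the branch points. Moreover,
$$\sum_e\operatorname{Res}_e\Phi\,D_1^{(r+1)}=-\frac k{12}\,D_0^{(r)}.\tag{3.5}$$
Indeed, in the coordinate $t=(x-e)^{1/2}$ we have $\lambda\sim ct^2dt$ and $\Phi\sim ct^3/3$. By (L1), the singular part of $D_2^{(r)}(p,\bar p)$ is $-D_0^{(r)}dt^2/(4t^2)$. So (L3) gives $D_1^{(r+1)}=-D_0^{(r)}dt/(8ct^4)+\mathcal O(t^{-2})dt$. Each of the $2k$ branch points thus contributes $-D_0^{(r)}/24$.

### 3.3. Identification of the expansion

By (3.2) and (3.5), $\Theta(\partial_N)=-\frac k{12N}+\mathcal O(N^{-2})$. We may therefore define
$$T_\alpha(N;\xi)=\theta(\xi)\exp\Big(-\int_N^\infty\Big(\Theta(\partial_N)+\frac k{12N'}\Big)dN'\Big).\tag{3.6}$$
This is a Gevrey family. Each member depends only on its chamber, so it is defined on a sector of opening greater than $\pi$. By Watson's theorem, it is the Borel sum of its expansion, which we temporarily call $\widetilde T$.

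By Lemma 3.1, $\delta\log T_\alpha-\Theta(\delta)$ is independent of $N$ for $\delta=\partial_{v_j},\partial_{\mu_j}$. We evaluate it as $N\to\infty$, using (2.3), (3.2) and $\nabla_\mu\theta=\tau\nabla_v\theta+2\pi iv\,\theta$. This gives
$$d\log T_\alpha=\Theta+\frac k{12}\frac{dN}N+2\pi i\,v\cdot d\mu.\tag{3.7}$$

**Proposition 3.4.** *We have $\widetilde T=\widehat T$. If $\mathcal C$ is a path from $q$ to $p$, along which all functions are continued, then*
$$\widehat T\,\widehat K(p,q)=\mathsf e(p,q)\sum_{\nu\in\mathbb Z^{k-1}+\mu}e^{\pi i\nu\cdot\tau\nu+2\pi i\nu\cdot(v+u(p)-u(q))}\,\mathcal Z(\nu\cdot B+\mathcal C).\tag{3.8}$$

*Proof.* **Step 1: the RH system.** The system $D_n=\widetilde TW_n$, marked or not, satisfies (L1)–(L3). Combine (3.2) and (3.7) with the expansion of a bordered determinant. This gives
$$\partial_{v_j}D_n(J)=\oint_{A_j}D_{n+1}(\cdot,J),\qquad\partial_ND_0=\sum_e\operatorname{Res}_e\Phi D_1+\frac k{12N}D_0.\tag{3.9}$$
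In the marked case, the cycles avoid a small disc containing $p_0$ and $q_0$.

**Step 2: a second solution.** For a chain $\mathcal C'$, put
$$\omega_n^{\mathcal C'}(J)=\sum_{\substack{g,l\ge0\\(g,n+l)\ne(0,1)}}\frac{N^{2-2g-n-l}}{l!}\int_{(\mathcal C')^l}\omega_{g,n+l}(J,\cdot).$$
Let $D'_0$ be $\widehat T$ in the unmarked case. In the marked case, let it be the right side of (3.8) at $(p_0,q_0)$, with $\mathcal C$ a short path. Define $D_n'(J)$ by multiplying the $\nu$th term of $D'_0$ by
$$\sum_{\text{partitions of }J}\ \prod_{\text{blocks }J'}\omega^{\mathcal C'}_{|J'|}(J'),\qquad\mathcal C'=\nu\cdot B\ \text{ or }\ \nu\cdot B+\mathcal C.\tag{3.10}$$

The form $\int_{\mathcal C'}\omega_{0,2}$ has $A$-periods $2\pi i\nu$, and residues $\pm1$ at the marked points. This gives (L1) and the first equation in (3.9). Integrating the extra variables in (1.2) over $\mathcal C'$ gives (L2) and (L3). The second equation in (3.9) follows from (1.3) and the two exceptional values stated after it.

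**Step 3: uniqueness.** The difference $D''=D-D'$ satisfies (L1)–(L3) and (3.9). By (2.3) and (3.6), the leading coefficient of $D''_0$ vanishes.

Suppose $D''\ne0$, and let $r$ be the lowest order at which some $D''_n$ is nonzero. The second equation in (3.9), together with (3.5), gives $r\,D_0''^{(r)}=0$. So $D_0''^{(r)}$ vanishes for all $v$.

We now use induction on $n$. The form $D_{n+1}''^{(r)}$ has no poles, by (L1) and regularity at the branch points. Its $A$-periods vanish by (3.9). Hence it is zero, a contradiction.

Thus $D=D'$. Formula (3.8) extends to all $p,q$ by analytic continuation. $\square$

**Proof of the summability in Theorem 1.1.** For $\widehat T$, this has now been shown. For $\widehat F$, definition (1.4) gives
$$e^{\widehat F}=\int_{[0,1]^{k-1}}\widehat T(N;0,v)\,dv.$$
The cube may meet the zero set of $\theta(0,\cdot)$, but the coefficients of $\widehat T$ are entire.

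Every point of the cube is the centre of a circle, in some complex line, on which $\theta(0,\cdot)\ne0$. Translates of that circle work for nearby points. By compactness and the mean value property, there is a measure $\varrho$, compactly supported in $\{\theta(0,\cdot)\neq0\}$, such that $\int f\,d\varrho=\int_{[0,1]^{k-1}}f\,dv$ for all entire $f$. Put
$$Z_\alpha=\int T_\alpha(N;0,v)\,d\varrho(v),\qquad F_\alpha=\log Z_\alpha.\tag{3.11}$$
Then $F_\alpha$ is a Gevrey family on sectors of opening greater than $\pi$, with expansion $\widehat F$. Watson's theorem applies. $\square$

## 4. Crossing a Stokes direction

Extend $T_\alpha$ to the data $G(\xi)+\eta$ of Lemma 2.2 by
$$T_\alpha(N;\xi,\eta)=T_\alpha(N;\xi)\exp\int_{G(\xi)}^{G(\xi)+\eta}\Theta,$$
integrating along the straight segment at fixed $N$. After increasing $C$, this is bounded for $|\eta|\le|N|^{-C}$. By Lemma 3.1 and (3.7),
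$$d\log T_\alpha=\Theta+\frac k{12}\frac{dN}N+\vartheta_\alpha,\tag{4.1}$$
where $\vartheta_\alpha$ is a holomorphic one-form in $(\xi,\eta)$ alone.

### 4.1. The general transition

Let $\alpha_0$ be any Stokes direction. Let $\varepsilon=(e^{-NS_{\mathsf c}})_{\mathsf c}$, where $\mathsf c$ runs over all saddle connections of that direction.

**Proposition 4.1.** *Locally in $\xi$, there are functions $\eta',\Xi_0,\Xi_1$ of $(\xi,\eta,\varepsilon)$, holomorphic near $\eta=0$, $\varepsilon=0$, such that*
$$T_-(N;\xi,\eta)=e^{\Xi_0+N\Xi_1}\,T_+(N;\xi,\eta').\tag{4.2}$$
*All three vanish at $(\eta,\varepsilon)=(0,0)$, and $\Xi_1$ vanishes whenever $\varepsilon=0$. The same holds with $+$ and $-$ exchanged.*

*Proof.* **Step 1: the limiting rays.** At $\alpha_0$, the trajectories from the zeros form a forest. Its finite edges are the saddle connections.

As $\alpha\downarrow\alpha_0$, each ray converges to the path in the forest that takes the leftmost turn at every vertex. As $\alpha\uparrow\alpha_0$, it takes the rightmost turn. On either side, the faces are those of the forest, together with one thin face containing each finite edge.

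Start from the solution below $\alpha_0$, and discard the thin faces. We obtain a matrix $M_D$ on each face $D$ of the forest. The jump across an edge is the ordered product of the jumps of the rays along it. On an infinite edge all these rays run outwards, so the product is triangular.

**Step 2: the new thin faces.** Let $\mathsf c$ run from $z$ to $z'$, with $D$ on its left and $D'$ on its right. Let $p$ be the lift that is recessive in this direction. On the thin face of $\mathsf c$ above $\alpha_0$, define
$$M=\big(\psi_D(p),\ \psi_{D'}(\bar p)\big),\tag{4.3}$$
continued analytically. Keep $M_D$ on the other faces.

Consider a new ray that follows the boundary of $D$, with $D$ on its left. By (4.3), any adjacent thin face takes its recessive column from $M_D$. An adjacent face that is not thin is either $D$ itself or lies across an infinite edge from $D$. In every case, the two recessive columns along the ray are proportional. So the new jumps have the form (2.1).

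The new data are read off from the values of $M$ in the corners at each vertex. At a vertex, every factor $e^{-N\varphi_\ell}$ in the old jumps is a monomial in $\varepsilon$. Hence the new data are rational functions $G'(G,\varepsilon)$.

Apart from the old diagonal entries, the denominators are the determinants of (4.3), relative to $\det M_D$. At $\varepsilon=0$ the jump across $\mathsf c$, evaluated at either end, is triangular. So these determinants are nonzero, and $G'$ is holomorphic near $\varepsilon=0$.

For arbitrary small $\varepsilon$, condition (i) holds by construction. Condition (ii) holds because the total jump across each infinite edge is unchanged. The new $M$ also satisfies (c), since it differs from the $M_D$ at infinity by jumps of the form (2.1).

Suppose $G=G(\xi)$ and $\varepsilon=0$. Near a vertex, only the rays starting there have off-diagonal entries. Then (4.3) just selects branches of $m$ on the new thin faces. So $G'$ is the point $G(\xi)$ of the upper chamber. We define $\eta'$ by $G'=G(\xi)+\eta'$.

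**Step 3: comparison of the Malgrange forms.** Deform the rays in (3.1) onto the forest. The integral along a ray is unchanged if its orientation is reversed and its jump is inverted.

Write the total jump across an edge as $G_{\rm tot}=G_1\cdots G_r$, and put $P_i=G_1\cdots G_{i-1}$. The integrands on this edge add up to
$$\operatorname{tr}\big(M_-^{-1}M_-'\,dG_{\rm tot}G_{\rm tot}^{-1}\big)+\sum_i\operatorname{tr}\big(P_i^{-1}P_i'\,dG_i\,G_i^{-1}\big).\tag{4.4}$$
The first term is the same for both chambers. The second vanishes on infinite edges.

On a finite edge $\mathsf c$, use the coordinate $t=\varphi\in[0,S_{\mathsf c}]$. Upper entries carry the factor $e^{-Nt}$, and lower entries carry $e^{-N(S_{\mathsf c}-t)}$. Each term of the second trace contains equally many of each, and at least one. So its $dN$ component integrates to $N$ times a holomorphic function of $(G,\varepsilon)$ that vanishes at $\varepsilon=0$.

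By (4.1), it follows that
$$\frac d{dN}\log\frac{T_-(N;\xi,\eta)}{T_+(N;\xi,\eta')}=f_0+Nf_1,$$
where $f_0,f_1$ are holomorphic in $(\xi,\eta,\varepsilon)$ and vanish at $\varepsilon=0$.

Integrate their power series in $\varepsilon$ term by term. The result converges, because all the $S_{\mathsf c}$ lie on one ray. This gives (4.2), with a constant of integration depending on $(\xi,\eta)$. For $\eta=0$ that constant vanishes, since both $T_\pm$ tend to $\theta(\xi)$.

Exchanging left and right proves the last assertion. $\square$

When $\eta=0$, only rays from branch points have $s_\ell\neq0$. Every monomial in $\varepsilon$ that occurs in the proof then involves a saddle connection with an end at a branch point. Hence
$$T_+-T_-,\ \ F_+-F_-=\mathcal O\big(|N|^C|e^{-NS}|\big),\tag{4.5}$$
where $S$ is the shortest action of such a connection in the direction $\alpha_0$. If there is none, the differences vanish.

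### 4.2. Proof of Theorem 1.3(a)

Choose the branches of $m$ to be continuous across $\mathsf c$. Let $s,s'$ be the entries of the two rays along $\mathsf c$, and put
$$U=se^{-Nt},\qquad U'=s'e^{-N(S_{\mathsf c}-t)}.$$
Applying (2.4) at both ends shows that $ss'$ is the multiplier of $m$ along $\gamma$. So $UU'=X$.

The factorizations of the jump across $\mathsf c$, below and above $\alpha_0$, are
$$\begin{pmatrix}1&U\\0&1\end{pmatrix}\begin{pmatrix}1&0\\-U'&1\end{pmatrix}=\begin{pmatrix}1-X&0\\-U'&1\end{pmatrix}\begin{pmatrix}1&U/(1-X)\\0&1/(1-X)\end{pmatrix}.$$
The diagonal entries change by $e^{\mathsf L}$ and $e^{-\mathsf L}$ on the two lifts of $\mathsf c$. In other words, the chain in (3.4) changes by $\mathsf L\gamma$. Up to rescaling columns, the new data are therefore $G(\xi')$, where
$$\xi'=(\mu',v')=\Big(\mu+\frac{\mathbf b\,\mathsf L}{2\pi i},\ v+\frac{\mathbf a\,\mathsf L}{2\pi i}\Big).$$

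The $dN$ component of the second term of (4.4) is $-NX(S_{\mathsf c}-t)\,dt$ for the left factorization. For the right one, it is $NX(t+\partial_N\mathsf L)\,dt$. Since $(1-X)\partial_N\mathsf L=S_{\mathsf c}X$, their difference integrates to
$$NXS_{\mathsf c}^2+NXS_{\mathsf c}\,\partial_N\mathsf L=NS_{\mathsf c}\,\partial_N\mathsf L.$$
Now (3.7) gives
$$\frac d{dN}\log\frac{T_+(N;\xi')}{T_-(N;\xi)}=\Big(\frac{NS_{\mathsf c}}{2\pi i}+\mathbf b\cdot v'\Big)\partial_N\mathsf L.$$
We integrate from $N=\infty$, using $\partial_N\operatorname{Li}_2(X)=S_{\mathsf c}\mathsf L$, and obtain (1.5). $\square$

### 4.3. Proof of Theorem 1.3(b)

Use the frame $(m,m^\circ)$ on all faces around the node. The ray from $e$ along $\mathsf c$ then has $s=-1$. Below $\alpha_0$ it continues along the right half of $\Gamma$, and above $\alpha_0$ along the left half.

So the new data differ from $G(\xi)$ only on the two rays forming $\Gamma$. The right one has entry $-\varepsilon$ and the left one has entry $\varepsilon$, where $\varepsilon=e^{-NS_{\mathsf c}}$.

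All jumps involved are upper triangular, so the second term of (4.4) vanishes. Also, by Lemma 3.1, $\Theta$ is closed in the independent variables $(N,\varepsilon)$. Comparing derivatives in $N$, and limits as $N\to\infty$, gives
$$\log\frac{T_-}{T_+}=\int_0^{e^{-NS_{\mathsf c}}}\Theta(\partial_\varepsilon)\,d\varepsilon=-\frac1{2\pi i}\int_\Gamma e^{-N\varphi}K(p,\bar p)\,dx+\mathcal O\big(|N|^C|e^{-2NS_{\mathsf c}}|\big).$$
Hence, to all orders at the saddle point,
$$T_+-T_-\sim\frac1{2\pi i}\int_\Gamma e^{-N\varphi}\,\widehat T\widehat K(p,\bar p)\,dx.$$
Set $\mu=0$, insert (3.8), and integrate against $\varrho$. Only the term $\nu=0$ survives. Dividing by $Z_-\sim\mathcal Z(0)$ gives (1.6). $\square$

## 5. Analytic continuation in the Borel plane

### 5.1. An algebra stable under transitions

Let $\mathfrak A_\alpha$ be the algebra generated by $N$, $1/Z_\alpha$, $F_\alpha$, and all the functions
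$$\int\partial_\eta^{\,l}T_\alpha(N;\xi,0)\,d\varrho'(\xi).$$
Here $l$ is any multi-index, and any local coordinates and branches are allowed. The measure $\varrho'$ is complex, with compact support in $\{\theta\ne0\}$ inside the domain of those coordinates.

This algebra contains $T_\alpha(\cdot\,;\xi)$ and $Z_\alpha$. By Cauchy's estimates, its elements are tempered on the sector belonging to the chamber of $\alpha$.

Let $\alpha,\alpha'$ lie in adjacent chambers separated by $\alpha_0$. Let $\Lambda\subset e^{i\alpha_0}[0,\infty)$ be the semigroup generated by $0$ and the actions of that direction. Then every $f\in\mathfrak A_\alpha$ has coefficients $f_\omega\in\mathfrak A_{\alpha'}$ such that, for all $L$,
$$f=\sum_{\omega\in\Lambda,\ |\omega|<L}e^{-N\omega}f_\omega+\mathcal O\big(|N|^{C}e^{-L\operatorname{Re}(Ne^{i\alpha_0})}\big).\tag{5.1}$$

To prove this, regard $\varepsilon$ in (4.2) as an independent variable. The right side is holomorphic and bounded for $|\eta|,|\varepsilon|\le|N|^{-C}$. Its Taylor coefficients are combinations of the $\partial_\eta^{\,l}T_+(N;\xi,0)$, with coefficients polynomial in $N$ and holomorphic in $\xi$. Taylor's formula therefore gives (5.1) for the integrals above.

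The term $\omega=0$ of $Z_\alpha$ is $Z_{\alpha'}$. The geometric and logarithmic series then give (5.1) for $1/Z_\alpha$ and $F_\alpha$. Finally, (5.1) is preserved by sums and products.

### 5.2. Crossing one ray

For $f\in\mathfrak A_\alpha$ and $\arg\zeta$ in the chamber of $\alpha$, define
$$f^\flat(\zeta)=\frac1{2\pi i}\int f(N)e^{N\zeta}\,dN.$$
The contour stays in the domain of $f$. It comes from infinity in the direction $-\arg\zeta-\frac\pi2-\delta$ and leaves in the direction $-\arg\zeta+\frac\pi2+\delta$, with $\delta>0$ small. If $f$ is a Borel sum, then $f^\flat$ is the Borel transform, by Laplace inversion.

**Lemma 5.1.** *Let $\zeta_0\in e^{i\alpha_0}\mathbb R_+\setminus\Lambda$. Then $f^\flat$ extends to a disc around $\zeta_0$, whose radius does not depend on $f$. On the far side of the ray,*
$$f^\flat(\zeta)=\sum_{\omega\in\Lambda,\ |\omega|<|\zeta_0|}f_\omega^\flat(\zeta-\omega).\tag{5.2}$$

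*Proof.* By rotation and reflection, assume that $\alpha_0=0$ and $\alpha<0$. Fix $L>\zeta_0$. Split the contour at a large real point into an upper and a lower half.

The upper half may be taken in a fixed direction slightly greater than $\pi/2$. It then defines a holomorphic function near $\zeta_0$.

For $\operatorname{Im}\zeta<0$, take the lower half in a direction slightly greater than $-\pi/2$, and insert (5.1). For the remainder and the terms with $\omega>\zeta_0$, rotate the contour to the positive axis. For the terms with $\omega<\zeta_0$, rotate it to a fixed direction slightly less than $-\pi/2$. This is allowed because $f_\omega\in\mathfrak A_{\alpha'}$. All the resulting integrals are holomorphic near $\zeta_0$.

Now let $\operatorname{Im}\zeta>0$. Rotate the upper half to a direction slightly less than $\pi/2$, and insert (5.1) there too. The remainder and the terms with $\omega>\zeta_0$ can be rotated to the positive axis, where they cancel their counterparts from the lower half. The other terms combine to give (5.2). $\square$

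### 5.3. Proofs of Theorems 1.1 and 1.2 and Corollary 1.5

**End of the proof of Theorem 1.1.** The Borel transforms are holomorphic near $0$ and in every chamber. Apply the proof of Lemma 5.1 with (4.5) in place of (5.1). It shows that the functions in adjacent chambers agree across the ray for $|\zeta|<|S|$. $\square$

**Proof of Theorem 1.2.** We prove the following statement for all chambers and all $f\in\mathfrak A_\alpha$:

> $f^\flat$ continues along every path that starts at a point $\zeta_1$ of its chamber, avoids $\Lambda_L$, and has length less than $L-|\zeta_1|$.

We use induction on $\lfloor L/\min_{\mathsf c}|S_{\mathsf c}|\rfloor$. The path avoids $0$, so it splits into finitely many arcs. Each arc lies in a chamber or in one of the discs of Lemma 5.1, and we may take these discs as small as we wish.

On passing through a disc, apply (5.2). The term $\omega=0$ belongs to the next chamber, and we carry it on to the next arc.

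For a term with $\omega\ne0$, the points $0,\omega,\zeta_0$ lie on a line in this order. Therefore
$$|\zeta_0-\omega|=|\zeta_0|-|\omega|.$$
Also, $\omega+\Lambda_{L-|\omega|}\subset\Lambda_L$. So the rest of the path, translated by $-\omega$, satisfies the hypothesis with $L-|\omega|$ in place of $L$. The strict inequality in the hypothesis absorbs the size of the disc.

By induction, $f_\omega^\flat$ continues along the translated path. If $L<\min_{\mathsf c}|S_{\mathsf c}|$, no such terms occur, which starts the induction.

Taking $f=F_\alpha$ or $f=T_\alpha(\cdot\,;\xi)$ proves the theorem. $\square$

**Proof of Corollary 1.5.** Apply Cauchy's formula to the sectionally holomorphic function formed by the $F_\alpha$. For $n=2g-2$ and a fixed large $N_0$, it gives
$$F_g=\frac1{2\pi i}\sum_{\alpha_0\bmod2\pi}\int_{N_0e^{-i\alpha_0}}^{\infty e^{-i\alpha_0}}(F_+-F_-)\,N^{n-1}dN+\mathcal O(N_0^n).$$
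A jump of the form $aN^re^{-NS}(1+\mathcal O(1/N))$ contributes
$$\frac a{2\pi i}\,\Gamma(n+r)\,S^{-n-r}\big(1+\mathcal O(1/n)\big).$$
By (4.5), only the two directions of $\pm S_{\mathsf c}$ matter. They contribute equally, because $\widehat F$ is even.

In case (a), formula (1.5) gives
$$T_+-T_-=-\frac{NS_{\mathsf c}}{2\pi i}\,X\,\big(\theta(\xi)+\mathcal O(1/N)\big).$$
Integrating against $\varrho$ gives $r=1$ and $a=-\sigma_{\mathsf c}e^{\pi i\mathbf b\cdot\tau\mathbf b}S_{\mathsf c}/(2\pi i)$.

In case (b), formula (1.6) gives $r=-\frac12$ and $a=\mathsf e(p,\bar p)\,(2\pi/\varphi''(z))^{1/2}/(2\pi i)$. $\square$

## 6. Hankel determinant asymptotics

We prove Theorem 1.4 by comparing the ratios of consecutive terms on the two sides of (1.7). We first add a particle and then rescale the potential.

### 6.1. The deformation

For $(s,t)$ near $(1,1)$, consider the equilibrium measure of mass $t$ in the potential $sV$. It remains $k$-cut regular, and its endpoints are analytic in $(s,t)$ [KM]. Let $I(s,t)$ be its energy and $\lambda_{s,t}$ its differential.

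The $A$-periods of $\lambda_{s,t}$ vanish. Put $\Omega(s,t)=\frac1{2\pi i}\oint_B\lambda_{s,t}$. When $Nt$ is an integer, $N\Omega(s,t)$ agrees modulo integers with the corresponding vector in (1.1).

We use the variational formula [EO, Theorem 5.1]. Suppose that, at fixed $x$, $\partial\lambda=\int_{\mathcal C}\omega_{0,2}$, where $\mathcal C$ is a path or a weighted contour away from the branch points. Then
$$\partial\omega_{g,n}=\int_{\mathcal C}\omega_{g,n+1},\qquad(g,n)\ne(0,0).\tag{6.1}$$
This includes the existence of a function $F_1=\omega_{1,0}$, which we normalize by $F_1(1,1)=0$.

Comparing poles and $A$-periods identifies $\mathcal C$ in our two cases:

- For $\partial_s$, the operator $\int_{\mathcal C}$ is $\frac12(\operatorname{Res}_{\infty_+}-\operatorname{Res}_{\infty_-})V$. On forms that are odd under $p\mapsto\bar p$, this equals $\operatorname{Res}_{\infty_+}V$.
- For $\partial_t$, it is integration along the path $\mathcal C_\infty$ from $\infty_+$ to $\infty_-$ that follows $(b_k,\infty)$ and turns around $b_k$.

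The Euler–Lagrange constant is $\partial_tI$. As $x\to+\infty$, with $p$ on the first sheet,
$$\int_p^{\bar p}\lambda_{s,t}=sV(x)-2t\log x-\partial_tI+o(1).$$
Differentiating twice in $t$ gives
$$-\partial_t^3I=\iiint_{\mathcal C_\infty}\omega_{0,3}.\tag{6.2}$$

For real $v$ and $s,t\in[1,1+1/N]$, put
$$\mathcal P(s,t)=N^{-k/12}e^{-N^2I(s,t)+F_1(s,t)}\;T_\alpha^{s,t}\big(N;0,\,v+N(\Omega(s,t)-\Omega(1,1))\big).$$
This is well defined, because $\theta(0,\cdot)$ has no real zeros for these curves [CFWW, Lemma 3.2].

Let $\mathsf K$ be the limit of $x(p)x(q)K(p,q)$ as $p\to\infty_-$ and $q\to\infty_+$. We take it at $(s,t)=(1,1)$, with $m$ continued along $\mathcal C_\infty$.

**Lemma 6.1.** *There is a constant $c_1\neq0$ such that, uniformly in real $v$,*
$$\partial_s\log\mathcal P=-N^2\partial_sI+N\operatorname{Res}_{\infty_+}Vw+\mathcal O(e^{-cN}),\tag{6.3}$$
$$\frac{\mathcal P(1,1+1/N)}{\mathcal P(1,1)}=c_1e^{-N\partial_tI(1,1)}\,\mathsf K\,\big(1+\mathcal O(e^{-cN})\big).\tag{6.4}$$
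*In (6.3), $w$ has the same parameters as $T^{s,t}_\alpha$, and the residue refers to its asymptotic expansion in $1/x$.*

*Proof.* We first check both identities as formal series.

Apply (6.1) to the logarithm of the $\nu$th term of $\mathcal P$. Its $s$-derivative is
$$-N^2\partial_sI+N\operatorname{Res}_{\infty_+}V\,\omega_1^{\nu\cdot B}.$$
The equality $D_1=D_1'$ from the proof of Proposition 3.4 then gives (6.3).

Next, expand the same logarithm in Taylor series at $t=1$, using (6.1) and (6.2). Passing to $t=1+1/N$ has three effects:

- It produces the factor $e^{-N\partial_tI-\partial_t^2I/2}$.
- It shifts $v$ by $u(\infty_-)-u(\infty_+)$.
- It replaces $\mathcal Z(\nu\cdot B)$ by $\mathcal Z(\nu\cdot B+\mathcal C_\infty)$.

Comparison with (3.8) gives (6.4). The leading term of $\mathsf K$ is nonzero, because the shift of $v$ is real.

Finally, Lemma 2.1 holds holomorphically in the curve. Gevrey families are preserved by differentiation in a parameter, and by substituting a convergent series in $1/N$ for a parameter. After removing the explicit factors, the discrepancies in (6.3) and (6.4) are therefore Gevrey families with zero expansion. Hence they are exponentially small. $\square$

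### 6.2. Proof of Theorem 1.4

Consider the RH problem $Y$ for the orthogonal polynomials of degree $n=Nt\in\{N,N+1\}$ with weight $e^{-NsV}$. Let $M_V$ be the matrix obtained after opening the lenses, as in [CFWW, Section 4]. We use the standard identities
$$(Y^{-1}Y')_{11}(x)=\mathbb E\sum_{i=1}^n\frac1{x-x_i},\qquad\frac{H_{n+1}}{H_n}=-2\pi i\lim_{x\to\infty}x^{n+1}Y_{12}(x),$$
where the $x_i$ are the eigenvalues of the associated ensemble. They give
$$\partial_s\log H_n=-N^2\partial_sI+N\operatorname{Res}_\infty V\,(M_V^{-1}M_V')_{11}\,dx,\tag{6.5}$$
$$\frac{H_{n+1}}{H_n}=-2\pi i\,e^{-N\partial_tI}\lim_{x\to\infty}x\,(M_V)_{12}.\tag{6.6}$$

The main parametrix for $M_V$ is given in [CFWW, Section 5.1]. By the prime form identity of [CFWW, Section 3.3], it is our $M_\infty$ with $\xi=(0,N\Omega(s,t))$, up to constant normalizations. Its local parametrices are the Airy parametrices of Lemma 2.1 for the direction $0$. By regularity, all its other jumps are exponentially close to $I$.

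So the small norm problem for $M_V$ differs from ours only by exponentially small jumps. In (6.5) and (6.6), we may therefore replace the quantities built from $M_V$ by $w$ and by a constant multiple of $\mathsf K$.

Take $v=N\Omega(1,1)$. Apply (6.4) and (6.6) at $s=1$. Then integrate (6.3) and (6.5) over $1\le s\le1+1/N$, at $t=1+1/N$. For some constant $c_2\neq0$, this gives
$$\frac{H_{N+1}(e^{-(N+1)V})}{H_N(e^{-NV})}=c_2\,\frac{\mathcal P(1+1/N,1+1/N)}{\mathcal P(1,1)}\,\big(1+\mathcal O(e^{-cN})\big).\tag{6.7}$$

On the diagonal we have $\lambda_{s,s}=s\lambda$ and $I(s,s)=s^2I_V$. Also $F_1(s,s)=-\frac k{12}\log s$, by (6.1) and the value of (1.3) at $(g,n)=(1,0)$. Moreover, $T_\alpha$ depends on $N$ and $\lambda$ only through $N\lambda$.

Hence the ratio on the right of (6.7) is $\mathcal P_{N+1}/\mathcal P_N$, where
$$\mathcal P_N=N^{-k/12}e^{-N^2I_V}\,T_\alpha(N;0,N\Omega).$$
Multiplying these relations, we find
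$$H_N(e^{-NV})=c_3\,c_2^N\,\mathcal P_N\,\big(1+\mathcal O(e^{-cN})\big)$$
for some $c_3\ne0$. Since $T_\alpha(N;0,N\Omega)=\theta(0,N\Omega)+\mathcal O(1/N)$, formula (1.1) forces $c_2=2\pi$ and $c_3=C_V$. $\square$
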